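# A phase transition in the isomorphism problem for q-Gaussian factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma_q(n)$ be the von Neumann algebra of $n<\infty$ $q$-Gaussian variables. We prove that it is a free group factor when $nq^2<1$, and that it is not a free group factor when $nq^2$ exceeds a constant, which is uniform for $q$ in compact subsets of $(-1,1)$. For each fixed $q\ne0$, the factor determines $n$ up to a bounded multiplicative error.

## 1. Results

For $-1<q<1$, a $q$-Gaussian tuple $X=(X_1,\dots,X_n)$ [BS] is a tuple of self-adjoint operators with moments
$$\tau(X_{i_1}\cdots X_{i_k})=\sum_\pi q^{\operatorname{cr}(\pi)}.$$
The sum is over pairings that join equal indices, and $\operatorname{cr}$ counts crossings. These tuples are the limits in Speicher's central limit theorem [Sp], and they form the tracial case $t=1$ of Blitvić's two-parameter theorem [Bl].

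Write $A_q(n)$ and $\Gamma_q(n)$ for the C\*-algebra and von Neumann algebra generated by $X$. For $n\ge2$, $\Gamma_q(n)$ is a II$_1$ factor [Ri], and $\Gamma_0(n)=L(\mathbb F_n)$. The basic question is whether $q\neq0$ gives new factors.

**Previous results.**

- Guionnet and Shlyakhtenko [GS], using estimates of Dabrowski [Da], proved $\Gamma_q(n)\cong L(\mathbb F_n)$ for $|q|$ below a small threshold depending on $n$. The power series estimates behind this method, as written out in [Ne], require $n^2|q|$ to be small.
- Miyagawa and Speicher [MS] constructed conjugate variables for all $q$ and all finite $n$. They took the resulting maximality of the free entropy dimension as an indication that these might all be free group factors.
- For $n=\infty$, non-isomorphism with the free case was proved in [BCKW] for C\*-algebras and by Caspers [Ca] for factors. Ding and Yang [DY] then showed that $\Gamma_q(\infty)$ determines $q$. These proofs use a failure of the Akemann–Ostrand property that is special to infinitely many generators.

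For finite $n$, the problem beyond small $|q|$ is recorded as open in [AJW] and [DY]. To my knowledge, no two of the factors $\Gamma_q(n)$ with $2\le n<\infty$ were known to be non-isomorphic.

Call two II$_1$ factors *stably isomorphic* if one is isomorphic to an amplification of the other.

**Theorem A.** *For every $q_0\in(0,1)$ there is a constant $K=K(q_0)$ with the following property. Let $|q|\le q_0$, $|p|<1$, $2\le n<\infty$ and $2\le m\le\infty$. Suppose that for some real $r\ge2$,*
$$n|q|^r\ge K\qquad\text{and}\qquad m|p|^r<1,$$
*where the second condition is regarded as true whenever $p=0$. Then $\Gamma_q(n)$ and $\Gamma_p(m)$ are not stably isomorphic.*

**Theorem B.** *If $nq^2<1$, there is a trace-preserving isomorphism $A_q(n)\cong A_0(n)$. In particular, $\Gamma_q(n)\cong L(\mathbb F_n)$.*

**Corollary.** *Let $0<|q|\le q_0$.*

1. *If $nq^2\ge K$, then $\Gamma_q(n)\not\cong L(\mathbb F_t)$ for every $1<t\le\infty$. By Theorem B, this threshold is sharp up to the constant.*
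2. *If $m\geq2$ and $n>K\max(m,q^{-2})$, then $\Gamma_q(n)\not\cong\Gamma_q(m)$. So for each $q\ne0$ the factors $\Gamma_q(n)$, $n<\infty$, fall into infinitely many isomorphism classes.*
3. *If $|p|<|q|$, then $\Gamma_p(n)\not\cong\Gamma_q(n)$ for all large finite $n$.*

*Proof.* For (1), take $r=2$, $p=0$ and $m\in\{2,\infty\}$. For (2) and (3), define $r$ by $n|q|^r=K$. In (3) we then have $n|p|^r=K|p/q|^r\to0$. ∎

The corresponding C\*-algebras are also non-isomorphic, because they have unique traces [AJW]. I do not decide the range $1\le nq^2<K$, and the constant $K$ obtained here grows as $q_0\to1$.

**Idea of the proofs.** For large $n$ one has $\frac1n\sum_aX_aX_iX_a\approx qX_i$. We perturb $X$ inside $\Gamma_q(n)$ to a tuple $Y$ that satisfies an *exact* cubic relation. Linearizing the relation shows that a nontrivial deformation of $Y$ forces the operator $\xi\mapsto\frac1n\sum_aY_a\xi Y_a$ to have spectrum near $q$ on the bimodule of the deformation. The Gaussian deformation of $\Gamma_p(m)$ cannot supply this spectrum. For Theorem B, we integrate an explicit vector field in the parameter $q$ using Hilbert space energy estimates.

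## 2. Wick calculus

We use the standard Fock space description [BKS]. Let $H=\mathbb C^n$. The words of length $k$ in the letters $1,\dots,n$ form a basis of $H^{\otimes k}$. We call the tensor positions *legs*, and write $|\xi|$ for the Euclidean norm of a tensor.

Let $\mathcal H_k$ be $H^{\otimes k}$ with the inner product given by $\sum_{\sigma\in S_k}q^{\operatorname{inv}(\sigma)}\sigma$. Then $L^2(\Gamma_q(n))=\bigoplus_k\mathcal H_k$. Write $\xi_k$ for the component of degree $k$, and $N$ for the degree operator.

A finite tensor $\xi$ corresponds to a unique polynomial $W(\xi)$ in $X$, and we usually identify the two. The adjoint reverses words and conjugates coefficients. For a word $w=i_1\cdots i_k$, put $X_w=X_{i_1}\cdots X_{i_k}$.

We use four known facts. The constants are locally uniform in $q\in(-1,1)$ and independent of the degrees.

**(F1)** [Bo2] The identity map $\iota_{k,l}:\mathcal H_k\otimes\mathcal H_l\to\mathcal H_{k+l}$ has norm at most $C$. Its adjoint $\Delta_{k,l}$ is the sum over all ways of moving $k$ legs to the front, preserving the order in both groups, with weight $q^{\text{inversions}}$.

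**(F2)** [Bo1] $\|\iota_{k,1}^{-1}\|\le C$ and $\|\iota_{1,k}^{-1}\|\le C$.

**(F3)** [Bo2] $\|W(\xi)\|\le C(k+1)\|\xi\|_2$ for $\xi\in\mathcal H_k$.

**(F4)** [EP] For homogeneous tensors,
$$W(\xi^1)\cdots W(\xi^s)=\sum_\pi q^{c(\pi)}\,W\big([\xi^1\otimes\cdots\otimes\xi^s]_\pi\big).$$
Here $\pi$ runs over partial pairings of the legs with no pair inside one factor, and $[\cdot]_\pi$ contracts the paired legs. The exponent $c(\pi)$ is the number of crossings plus, for each pair, the number of unpaired legs between its endpoints.

Consider (F4) with three factors. Let $x,y,z$ count the pairs joining factors 1–2, 2–3 and 1–3 respectively. Sort the legs of the three factors, preserving the order within each class, into the arrangements
$$(\text{unpaired},z,x),\qquad(x,\text{unpaired},y),\qquad(y,z,\text{unpaired}).$$
Then $c(\pi)$ is the sum of three contributions: the inversions of the sorting permutations, the crossings between pairs of the same type, and $z$ times the number of unpaired legs of the middle factor. This has two consequences.

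First, weight each $\pi$ by $q_0^{c(\pi)}$. Choosing the positions of $s$ legs contributes a Gaussian binomial coefficient, and matching $s$ legs contributes $[s]_{q_0}!$. Both are at most $(1-q_0)^{-s}$. Hence, for two or three factors of any degrees,
$$\sum_{\pi\text{ with }j\text{ pairs}}q_0^{c(\pi)}\le B^j,\qquad B=3(1-q_0)^{-3}.\tag{1}$$

Second, write $(\xi\otimes\xi')\#v=\xi v\xi'$ for the product in the algebra. Let $\zeta\in\mathcal H_a\otimes\mathcal H_b$ and $v\in\mathcal H_d$. The part of $\zeta\#v$ with given $(x,y,z)$ has degree $a+b+d-2(x+y+z)$, and its $L^2$-norm is at most
$$C\,|q|^{z(d-x-y)}\,n^{z/2}\,\|\zeta\|_2\|v\|_2.\tag{2}$$
Indeed, apart from the displayed power of $q$, this part is obtained by applying iterated maps $\Delta$, pairing the three groups of legs by the form $(u,u')\mapsto\tau(uu')$, and concatenating. Pairing legs of $\zeta$ with legs of $v$ is contractive by Cauchy–Schwarz. The pairing inside $\zeta$ has norm $(\dim\mathcal H_z)^{1/2}=n^{z/2}$.

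## 3. Dimension-free estimates

In Sections 3–6 we assume $0<|q|\le q_0$, and $C$ denotes constants depending only on $q_0$. Put
$$M=\Gamma_q(n),\qquad\delta=n^{-1/2},\qquad\varepsilon=\delta/|q|.$$

The following lemma goes back to Krein and Lax [La].

**Lemma 1.** *Let $\mathcal B$ be a Banach space included continuously and densely in a Hilbert space. Let $T$ be bounded on $\mathcal B$ and symmetric for the inner product.*

*(i) $T$ extends to the Hilbert space, with norm at most its spectral radius on $\mathcal B$.*

*(ii) Suppose $T$ is within distance $s$ of a compact operator on $\mathcal B$. Then the extension has essential norm at most $s$, and its eigenvectors with eigenvalues of modulus greater than $s$ lie in $\mathcal B$.*

*Proof.* For $x\in\mathcal B$ of Hilbert norm one, repeated Cauchy–Schwarz gives $\|Tx\|\le\|T^{2^j}x\|^{2^{-j}}$. This proves (i).

For $s'>s$, Riesz projections split $\mathcal B=\mathcal B_0\oplus\mathcal B_1$. Here $\mathcal B_0$ is finite-dimensional and carries the eigenvalues of modulus greater than $s'$, and the spectral radius on $\mathcal B_1$ is at most $s'$. The Hilbert space projection $1_{|T|>s'}$ fixes $\mathcal B_0$, and by (i) it kills $\mathcal B_1$. Its range is therefore $\mathcal B_0$. ∎

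Let $R=\sqrt{2B}$, and let $\mathcal A$ be the space of $x\in L^2(M)$ with
$$\|x\|_R:=\sum_kR^k|x_k|<\infty.$$
We have $\|x\|_2\le\|x\|_R$. Contracting some legs of $\xi$ with legs of $\xi'$ gives a tensor of Euclidean norm at most $|\xi||\xi'|$. Since $\sum_jB^jR^{-2j}=2$, (1) gives $\|xy\|_R\le2\|x\|_R\|y\|_R$. By Lemma 1(i), $\mathcal A$ is a \*-subalgebra of $M$ and $\|x\|\le2\|x\|_R$.

For a tuple $Z\in\mathcal A^n$, regard its degree $k$ part $Z^{(k)}$ as a tensor with one extra leg for the index, and put
$$\|Z\|_R=\delta\sum_kR^k|Z^{(k)}|.$$
Define
$$(U|V)=\frac1n\sum_aU_aV_a,\qquad \{U,V,Z\}_i=\frac1n\sum_aU_aV_iZ_a,\qquad \Theta_Ux=\frac1n\sum_aU_axU_a.$$
As above, the bilinear maps $(U|V)$, $xZ$ and $Zx$ have norm at most $2$.

The group $O(n)$ acts on $\mathcal A$ by automorphisms. Call a tuple $U$ *equivariant* if $i\mapsto U_i$ extends to an intertwiner $H\to\mathcal A$. By Schur's lemma, each $U^{(k)}:H\to H^{\otimes k}$ is then a multiple of a Euclidean isometry, and so $\|U_i\|_R=\|U\|_R$.

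Let $\mathcal E$ be the real Banach space of self-adjoint equivariant tuples. Since $-1\in O(n)$, only odd degrees occur. Thus $\mathcal E=\mathbb RX\oplus\mathcal E_{\ge3}$, where $\mathcal E_{\ge3}$ consists of the tuples supported in degrees at least $3$.

**Lemma 2.** *Let $U,V\in\mathcal E$, and let $Z\in\mathcal A^n$ be arbitrary.*

*(a) $\|\{U,V,Z\}\|_R\le C(|q|+\delta)\|U\|_R\|V\|_R\|Z\|_R$.*

*(b) $\|\{X,X,Z\}-qX(X|Z)\|_R\le C\delta\|Z\|_R$.*

*(c) On $\mathcal A$, and componentwise on $\mathcal A^n$, the operator $\Theta_U$ is within $C\delta\|U\|_R^2$ of a compact operator. For $U=X$ that operator can be taken to be $q^N$. In particular, $\|(X|X)-1\|_R\le C\delta$.*

*(d) $\big\|n^{-k}\sum_{|w|=k}U_w\otimes U_w^*\big\|_2\le(4\delta\|U\|_R^2)^k$.*

*Proof.* Expand all inputs into homogeneous parts. Normalize the equivariant parts to be isometries, so that their Euclidean norms as tensors are $\sqrt n$. By (1), it suffices to estimate the individual terms of (F4).

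(a) For a given $\pi$, first contract $U$ with $Z$, including the index $a$, and then contract the result with $V$. Each step costs at most $\sqrt n$. With the prefactor $1/n$, the resulting tensor has norm at most $|Z|$. Now distinguish three cases.

- If no pair joins $U$ to $Z$, the first step applies the isometry $U$ to the index leg of $Z$. We gain a factor $\delta$.
- If every leg of $V$ is paired, the second step applies the transpose of the isometry $V$. We again gain a factor $\delta$.
- Otherwise some pair passes over an unpaired leg. Then $c(\pi)\ge1$, so $|q|^{c(\pi)}\le(|q|/q_0)\,q_0^{c(\pi)}$.

(b) The two gains of $\delta$ did not depend on the order of the factors. So in both $\frac1n\sum_aX_aX_iZ_a$ and $\frac1n\sum_aX_iX_aZ_a$ we may keep only the terms in which $X_a$ is paired with $Z$ and $X_i$ is unpaired. These terms agree, except for one extra factor $q$ in the first expression.

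(c) The tensor $\frac1n\sum_aU_a^{(k)}\otimes U_a^{(l)}$ has norm $\delta$. Hence the terms with no pair joining the two outer factors form an operator of norm at most $2\delta\|U\|_R^2$.

Consider the remaining terms for fixed $k,l$ and a middle factor of degree $d$. There are polynomially many in $d$, and each has $c(\pi)\ge d-k-l$. The norm of their sum on degree $d$ thus tends to $0$. Since $\mathcal A$ is an $\ell^1$-sum of finite-dimensional spaces, these terms define a compact operator. The sum over $k,l$ converges in norm.

For $U=X$, the only remaining term is $q^N$. For tuples, the index is an extra leg that is never contracted, and the proof is the same.

(d) On $\mathcal A\otimes\mathcal A^{op}$ use the norm $\sum_{k,l}R^{k+l}|\zeta_{k,l}|$. It dominates the $L^2$-norm, and by (1) multiplication has norm at most $4$. The element $\frac1n\sum_aU_a\otimes U_a$ has norm $\delta\|U\|_R^2$. Take its $k$-th power. ∎

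## 4. An exact cubic relation

**Proposition 3.** *If $\varepsilon$ is small enough in terms of $q_0$, there are $Y\in\mathcal E$ and $\kappa\in\mathbb R$ with $\|Y-X\|_R+|\kappa|\le C\varepsilon$ such that, with $Q=(Y|Y)$,*
$$\frac1n\sum_aY_aY_iY_a=\frac q2(QY_i+Y_iQ)+q\kappa Y_i\qquad(1\le i\le n).\tag{3}$$

*Proof.* The equation is invariant under unitary conjugation. As in DeTurck's trick, we add a term that breaks this invariance and then show that it vanishes. For $Y\in\mathcal E$ put
$$G(Y)=\{Y,Y,Y\}-\tfrac q2\big((Y|Y)Y+Y(Y|Y)\big),$$
$$g(Y)=(Y|X)-(X|Y),\qquad\widetilde G(Y)=G(Y)-\tfrac q2[g(Y),Y].$$
Both $G$ and $\widetilde G$ map $\mathcal E$ to $\mathcal E$. By Lemma 2(c), $\|\widetilde G(X)\|_R\le C\delta$.

Let $V\in\mathcal E$ and $u=(V|X)$. Use Lemma 2(b), its adjoint, and Lemma 2(c). Up to an error $C\delta\|V\|_R$, the part of $G(X+V)$ linear in $V$ is
$$q^NV+quX+qXu^*-qV-\tfrac q2\big((u+u^*)X+X(u+u^*)\big)=(q^N-q)V+\tfrac q2[u-u^*,X].$$
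Since $g(X+V)=u-u^*$, the commutator cancels in $\widetilde G$. Therefore
$$q^{-1}\widetilde G(X+V)=(q^{N-1}-1)V+\mathcal R(V),$$
where $\mathcal R$ is a cubic polynomial map. Its constant and linear terms have norm at most $C\varepsilon$. Its quadratic and cubic terms have norm at most $C$, by Lemma 2(a) and $\delta\le|q|$.

Write $\mathcal R(V)=\kappa(V)X+\mathcal R'(V)$ with $\mathcal R'(V)\in\mathcal E_{\ge3}$. On $\mathcal E_{\ge3}$ consider the map
$$V\longmapsto(1-q^{N-1})^{-1}\big(\mathcal R'(V)-\kappa(V)V\big).$$
Its value at $0$ has norm at most $C\varepsilon$. Its Lipschitz constant on the ball of radius $t\le1$ is at most $C(\varepsilon+t)$. For small $\varepsilon$ it therefore has a fixed point $V$ with $\|V\|_R+|\kappa(V)|\le C\varepsilon$. Setting $Y=X+V$, $\kappa=\kappa(V)$ and $g=g(Y)$, we obtain
$$G(Y)-q\kappa Y=\tfrac q2[g,Y].$$

Direct expansion gives $\sum_i[Y_i,G(Y)_i]=0$. Hence $\sum_i[Y_i,[Y_i,g]]=0$. Taking the inner product with $g$ gives $\sum_i\|[Y_i,g]\|_2^2=0$, which proves (3). ∎

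Fix this $Y$. Define a self-adjoint matrix $S\in M_n(M)$ by
$$S_{ia}=\tfrac1n(Y_aY_i-qY_iY_a)-\tfrac q2\,1_{i=a}\,(Q-1+\kappa).$$
For a Hilbert $M$-bimodule $\mathcal K$, and for $\xi\in\mathcal K$ and $\eta\in\mathcal K^n$, put
$$\Theta\xi=\frac1n\sum_aY_a\xi Y_a,\qquad D\xi=([Y_i,\xi])_i,\qquad(\mathcal L\eta)_i=\Theta\eta_i+\sum_a(S_{ia}\eta_a+\eta_aS_{ai}).$$
The operators $\Theta$ and $\mathcal L$ are self-adjoint, and $D^*\eta=\sum_i[Y_i,\eta_i]$.

**Lemma 4.** *On every Hilbert $M$-bimodule,*
$$(\mathcal L-q)D=-\frac q{2n}DD^*D.\tag{4}$$

*Proof.* Let $\eta=D\xi$, $u=\frac1n\sum_a\eta_aY_a$ and $v=\frac1n\sum_aY_a\eta_a$. The commutator of (3) with $\xi$ reads
$$\Theta\eta_i+\frac1n\sum_a(\eta_aY_iY_a+Y_aY_i\eta_a)=\frac q2\big(Q\eta_i+\eta_iQ+(u+v)Y_i+Y_i(u+v)\big)+q\kappa\eta_i.$$
Subtract $q(uY_i+Y_iv)$ from both sides and rearrange. This gives $((\mathcal L-q)\eta)_i=-\frac q2[Y_i,v-u]$. Finally, $v-u=\frac1nD^*\eta$. ∎

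There is a constant $C_0=C_0(q_0)\ge1$ such that the following hold.

**(Y1)** $\|Q-1\|\le C_0\varepsilon$, and $\|\Theta-q^N\|\le C_0\varepsilon$ on $L^2(M)$.

**(Y2)** $\Theta$ is within $C_0\delta$ of a compact operator on $\mathcal A^n$. Its essential norm on $L^2(M)$ is at most $C_0\delta$.

**(Y3)** $\|n^{-k}\sum_{|w|=k}Y_w\otimes Y_w^*\|_2\le(C_0\delta)^k$.

**(Y4)** Left and right multiplication by $S$ have norm at most $C_0\delta$ on $\mathcal A^n$, and $\|S\|_{M_n(M)}\le C_0\delta$.

The first three follow directly from Lemmas 1 and 2 and Proposition 3. For (Y4), parts (a) and (b) of Lemma 2 bound the map $Z\mapsto\{Y,Y,Z\}-qY(Y|Z)$ by
$$C\delta+C(|q|+\delta)\varepsilon\le C'\delta.$$
Also $|q|\,\|Q-1+\kappa\|_R\le C\delta$. This bounds left multiplication. Taking adjoints bounds right multiplication, and Lemma 1(i) gives the bound in $M_n(M)$.

## 5. Rigidity of the tuple $Y$

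Let $(P,\tau)$ be a tracial von Neumann algebra, $e\in P$ a nonzero projection, and $M\subset ePe$ a unital inclusion. Let $\sigma_k$ be trace-preserving automorphisms of $P$ such that
$$\sigma_k^2=\mathrm{id},\qquad\|\sigma_k(x)-x\|_2\to0\quad(x\in M).$$

**Theorem 5.** *Suppose that $\Theta$ has norm at most $\theta$ on $L^2(ePe)\ominus L^2(M)$, where*
$$C_0\delta\le\theta<|q|-2C_0\delta.\tag{5}$$
*Then for all large $k$ there is a nonzero $\xi\in eL^2(P)\sigma_k(e)$ with $Y_i\xi=\xi\sigma_k(Y_i)$ for all $i$.*

Define $\Theta_k,D_k,\mathcal L_k$ on all of $L^2(P)$ or $L^2(P)^n$ by the formulas of Section 4, with the right action twisted by $\sigma_k$. These operators and their adjoints converge strongly to the untwisted ones. Identity (4) holds on the bimodule $\mathcal K_k=eL^2(P)\sigma_k(e)$.

The untwisted $\Theta$ vanishes on $L^2(ePe)^\perp$. By (Y2), its essential norm on $L^2(P)$ is therefore at most $\theta$. We first transfer this bound to the twisted operators.

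**Lemma 6.** *If $\zeta_k\to0$ weakly in $L^2(P)$, then $|\langle\Theta_k\zeta_k,\zeta_k\rangle|\le\theta\|\zeta_k\|_2^2+o(1)$.*

*Proof.* We use a Kadec–Pełczyński splitting. Choose integers $j_k\to\infty$ so slowly that $2^{4^{j_k}}\max_i\|\sigma_k(Y_i)-Y_i\|_2\to0$. The intervals $(t,t^2]$ with $t=2^{2^j}$ and $j_k\le j<2j_k$ are disjoint. So we can choose one of them, $(t_k,t_k^2]$, such that $\|\zeta_k1_{(t_k,t_k^2]}(|\zeta_k|)\|_2\to0$. Put
$$a_k=\zeta_k1_{[0,t_k]}(|\zeta_k|),\qquad b_k=\zeta_k1_{(t_k^2,\infty)}(|\zeta_k|).$$
Then $\|a_k\|\le t_k$ and $\|b_k\|_1=O(t_k^{-2})$. The cross terms $\langle\Theta_ka_k,b_k\rangle$ therefore tend to $0$.

An $L^2$-bounded sequence that tends to $0$ in $L^1$ is weakly null. Hence $b_k$, $|b_k^*|$ and $\sigma_k(|b_k|)$ are weakly null, and so is $a_k$.

By the choice of $j_k$, $\|(\Theta_k-\Theta)a_k\|_2\to0$. Thus $|\langle\Theta_ka_k,a_k\rangle|\le\theta\|a_k\|_2^2+o(1)$.

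For $b\in L^2(P)$ with polar part $v$, we have $b=|b^*|^{1/2}v|b|^{1/2}$. For self-adjoint $y,y'\in P$, Cauchy–Schwarz gives
$$|\tau(b^*yby')|\le\big\||b^*|^{1/2}y|b^*|^{1/2}\big\|_2\,\big\||b|^{1/2}y'|b|^{1/2}\big\|_2.$$
Take $y=Y_i$ and $y'=\sigma_k(Y_i)$, and average over $i$:
$$|\langle\Theta_kb_k,b_k\rangle|\le\big\langle\Theta|b_k^*|,|b_k^*|\big\rangle^{1/2}\big\langle\Theta\sigma_k(|b_k|),\sigma_k(|b_k|)\big\rangle^{1/2}\le\theta\|b_k\|_2^2+o(1).$$
Since $\|a_k\|_2^2+\|b_k\|_2^2\le\|\zeta_k\|_2^2$, the lemma follows. ∎

*Proof of Theorem 5.* Suppose not. After passing to a subsequence, $D_k$ is injective on $\mathcal K_k$ for every $k$.

*Step 1: almost harmonic cocycles.* The antiunitary involution $J_k\xi=\sigma_k(\xi)^*$ preserves $\mathcal K_k$ and anticommutes with each component of $D_k$. It fixes $\xi_k^0=e\sigma_k(e)$. We have $\xi_k^0\to e$, and the numbers $\gamma_k=\|D_k\xi_k^0\|^{1/2}$ are eventually positive and tend to $0$.

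As in Ekeland's principle, let $\xi_k$ minimize the continuous, convex, coercive function
$$\xi\longmapsto\|D_k\xi\|+\gamma_k\|\xi-\xi_k^0\|$$
on the real Hilbert space of $J_k$-fixed vectors in $\mathcal K_k$. Comparison with $\xi_k^0$ gives $\|\xi_k-\xi_k^0\|\le\gamma_k$, so $\xi_k\to e$.

Put $\eta_k=D_k\xi_k/\|D_k\xi_k\|$. Minimality gives $|\operatorname{Re}\langle\eta_k,D_kh\rangle|\le\gamma_k\|h\|$ for every $J_k$-fixed $h\in\mathcal K_k$. The vector $h=D_k^*\eta_k$ is $J_k$-fixed, so $\|D_k^*\eta_k\|\le\gamma_k$. By (4),
$$(\mathcal L_k-q)\eta_k\to0.$$

*Step 2: compactness.* Pass to a subsequence with a weak limit $\eta$. Then $\eta\in L^2(ePe)^n$, $\mathcal L\eta=q\eta$ and $D^*\eta=0$. The weakly null sequence $\zeta_k=\eta_k-\eta$ also satisfies $(\mathcal L_k-q)\zeta_k\to0$. Lemma 6 and (Y4) give
$$|q|\,\|\zeta_k\|^2\le(\theta+2C_0\delta)\|\zeta_k\|^2+o(1).$$
By (5), $\eta_k\to\eta$ in norm. In particular, $\|\eta\|=1$.

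On the reducing subspace $(L^2(ePe)\ominus L^2(M))^n$ we have $\|\mathcal L\|<|q|$, so $\eta\in L^2(M)^n$. On $\mathcal A^n$, the operator $\mathcal L$ is within $3C_0\delta<|q|$ of a compact operator. Lemma 1(ii) therefore gives $\eta\in\mathcal A^n\subset M^n$.

*Step 3: the limit vanishes.* Write $\eta^i$ and $\eta_k^i$ for the components. Since $J_k\eta_k^i=-\eta_k^i$, passing to the limit gives $(\eta^i)^*=-\eta^i$. In $L^1(P)$ we have
$$\frac{[Y_i,\xi_k\xi_k^*]}{\|D_k\xi_k\|}=\eta_k^i\xi_k^*-\xi_k(\eta_k^i)^*\longrightarrow\eta^i-(\eta^i)^*=2\eta^i.$$
Multiply by the bounded element $\eta^i$, take the trace, and sum over $i$. The left side gives $0$ for every $k$, because $\sum_i[Y_i,\eta^i]=0$. The limit gives $-2\|\eta\|^2=-2$. This is a contradiction. ∎

## 6. Proof of Theorem A

**Choice of $K$.** Since $r\ge2$, we have $\varepsilon\le K^{-1/2}$. Take $K\ge3C_0^2$ and put
$$\theta=(1+C_0\varepsilon)(C_0\delta)^{2/r}\ge C_0\delta.$$
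The hypothesis $n|q|^r\ge K$ gives
$$(C_0\delta)^{2/r}\le3^{-1/r}|q|\le\Big(1-\frac1{2r}\Big)|q|.$$
Hence (5) holds as soon as $6C_0\varepsilon r<1$.

From $1\le n|q|^r\le\varepsilon^{-2}q_0^{\,r-2}$ we get $r\le2+2\log(1/\varepsilon)/\log(1/q_0)$. So $\varepsilon r$ is uniformly small when $K$ is large. We can thus fix $K=K(q_0)$ so that Proposition 3 applies, (5) holds, and $q_0+2C_0\varepsilon<1$.

**The deformation.** Suppose that $M=eP_0e$, where $P_0=M_l(\mathbb C)\otimes\Gamma_p(m)$ and $e\in P_0$ is a projection. Let
$$P=M_l(\mathbb C)\otimes\Gamma_p(2m),$$
with $P_0$ corresponding to the first of two copies of the alphabet. Rotations between the two copies give trace-preserving automorphisms $\alpha_t$ of $P$. Changing the sign of the second copy gives an automorphism $\beta$ that fixes $P_0$. This is the Gaussian version of Popa's malleable deformation [Po, Av]. The automorphisms $\sigma_k=\alpha_{\pi/(2k)}\beta$ are involutions, and they converge pointwise to the identity on $P_0$.

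**Lemma 7.** *(a) $\|\Theta\|\le\theta$ on $L^2(P)\ominus L^2(P_0)$.*

*(b) The operator $\Theta'\xi=\frac1n\sum_aY_a\xi\,\alpha_{\pi/2}(Y_a)$ has norm at most $C_0\delta$ on $L^2(P)$.*

*Proof.* On $L^2(P_0)$ consider the positive finite rank operator
$$\rho_k=n^{-k}\sum_{|w|=k}\langle\,\cdot\,,Y_w\rangle Y_w.$$
By (Y1) and (Y3), its Schatten norms satisfy $\|\rho_k\|_{S_1}\le(1+C_0\varepsilon)^k$ and $\|\rho_k\|_{S_2}\le(C_0\delta)^k$. Interpolation gives $\|\rho_k\|_{S_{r'}}\le\theta^k$, where $1/r+1/r'=1$.

(a) Let $\zeta$ be a matrix whose entries are finite linear combinations of Wick words, each containing a letter of the second copy. Such $\zeta$ are dense in $L^2(P)\ominus L^2(P_0)$. Define $\Phi(v)=E_{P_0}(\zeta^*v\zeta)$ on $L^2(P_0)$, where $E_{P_0}$ is the conditional expectation. Then
$$\langle\Theta^k\zeta,\zeta\rangle=\operatorname{Tr}(\Phi\rho_k).$$

We claim that $\Phi\in S_r$; compare [Av]. Second-copy letters cannot be paired with letters of $v$, so only terms of (F4) with $z\ge1$ survive the expectation.

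If $p\ne0$, then $m<\infty$, and (2) shows that $\Phi$ has norm $O(|p|^d)$ on degree $d$. That space has dimension $l^2m^d$, and $\sum_d|p|^dm^{d/r}<\infty$. So $\Phi\in S_r$.

If $p=0$, every letter of $v$ must be paired with a letter of $\zeta$ or $\zeta^*$. Then $\Phi$ kills all but finitely many words, so it has finite rank.

Consequently $|\langle\Theta^k\zeta,\zeta\rangle|\le\|\Phi\|_{S_r}\theta^k$ for all $k$. The spectral measure of $\zeta$ is therefore supported in $[-\theta,\theta]$, and (a) follows by density.

(b) For any matrix $\zeta$ of polynomials, $\langle(\Theta')^k\zeta,\zeta\rangle=\operatorname{Tr}(\Phi'\rho_k)$, where
$$\Phi'(v)=\alpha_{-\pi/2}\big(E_{\alpha_{\pi/2}(P_0)}(\zeta^*v\zeta)\big).$$
An unpaired letter of $v$ is killed by this expectation, so $\Phi'$ has finite rank. Conclude as in (a), using the $S_2$ bound on $\rho_k$. ∎

**Conclusion.** First, the commutant of $Y$ in $ePe$ is $\mathbb Ce$. Indeed, if $x$ lies in this commutant and has trace zero, then $\Theta x=Qx$. By (Y1) and Lemma 7(a),
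$$(1-C_0\varepsilon)\|x\|_2\le\|\Theta x\|_2\le(q_0+C_0\varepsilon)\|x\|_2,$$
so $x=0$.

By Lemma 7(a), Theorem 5 applies. Fix a large $k$, put $s=\pi/(2k)$, and let $v$ be the polar part of the vector $\xi$ it provides. Then $Y_iv=v\alpha_s(Y_i)$. The projection $vv^*$ commutes with $Y$, so it equals $e$. Comparing traces gives $v^*v=\alpha_s(e)$.

Following Popa's iteration argument, put
$$u=v\,\alpha_s(v)\cdots\alpha_{(k-1)s}(v).$$
Then $uu^*=e$ and $Y_iu=u\,\alpha_{\pi/2}(Y_i)$. Hence $\Theta'u=Qu$, and $\|\Theta'\|\ge1-C_0\varepsilon>C_0\delta$. This contradicts Lemma 7(b), and Theorem A is proved. ∎

## 7. Proof of Theorem B

Fix $n$ and an interval $I=[-q_1,q_1]$ with $\lambda:=q_1\sqrt n\in(0,1)$. In this section constants may depend on $n$ and $q_1$, but not on $q\in I$. The strategy is Moser's: we write the $q$-derivative of the trace in terms of a vector field and integrate that field.

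### 7.1 Derivatives of Wick words

**Lemma 8.** $\sup_{k,l}\|\iota_{k,l}^{-1}\|\le C$.

*Proof.* Regard all maps as operators on the underlying tensor spaces. Then $\Delta_{k,l}=\iota_{k,l}^*\iota_{k,l}$ is positive on $\mathcal H_k\otimes\mathcal H_l$. So $c_{k,l}:=\|\iota_{k,l}^{-1}\|^2$ is both the norm and the spectral radius of $\Delta_{k,l}^{-1}$. By (F1),
$$(1\otimes\Delta_{l,1})\Delta_{k,l+1}=(\Delta_{k,l}\otimes1)\Delta_{k+l,1},\qquad\Delta_{k+l,1}=1\otimes\Delta_{l,1}+q^{l+1}F.$$
Here $F$ applies $\Delta_{k-1,1}$ to the first $k$ legs and then moves leg $k$ to the end.

On $\mathcal H_k\otimes\mathcal H_l\otimes H$, both $F$ and $(1\otimes\Delta_{l,1})^{-1}$ are uniformly bounded. This follows from (F1) and (F2), since only a bounded number of single legs are detached or attached.

Thus $\Delta_{k,l+1}$ is similar to $(\Delta_{k,l}\otimes1)(1+O(q_1^l))$. For $l$ at least some fixed $l_0$, we get $c_{k,l+1}\le(1-Cq_1^l)^{-1}c_{k,l}$, and the product of these factors converges. For $l\le l_0$, apply (F1) and (F2) repeatedly. ∎

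Let $\partial_i$ be the free difference quotient, $\partial_iX_w=\sum_{w=w'iw''}X_{w'}\otimes X_{w''}$. Related expansions of derivatives of Wick words appear in [MS].

**Lemma 9.** *Let $\xi\in\mathcal H_k$. The component $(\partial_iW(\xi))_{a,b}\in\mathcal H_a\otimes\mathcal H_b$ vanishes unless $k=a+b+1+2j$ for an integer $j\ge0$. In that case its norm is at most $C\lambda^j\|\xi\|_2$.*

*Proof.* By (F4), $W(iw)=X_iW(w)-\sum_{t:w_t=i}q^{t-1}W(w\setminus t)$. Induction gives
$$W(w)=\sum_\pi(-1)^{|\pi|}q^{c(\pi)+2\operatorname{nest}(\pi)}X_{w\setminus\pi}.$$
Here $\pi$ runs over all partial pairings of equal letters, and $\operatorname{nest}$ counts nestings of pairs.

Differentiate at an unpaired position $t$, and fix the set $\pi_0$ of the $j$ pairs that pass over $t$. A pair of $\pi_0$ collects one factor $q$ for each leg outside $\pi_0$ that lies beneath it, whether that leg is paired or not. So the sum over the remaining pairs reconstructs a Wick word on each side of $t$.

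Any two pairs of $\pi_0$ cross or nest. The weight of $\pi_0$ is therefore
$$(-1)^jq^{j(j+1)/2}\,q^{\operatorname{nest}(\pi_0)}$$
times the weights for moving its legs next to $t$.

It follows that the $(a,b)$ component is $(-1)^jq^{j(j+1)/2}$ times the following composition.

1. Apply the identity map $\mathcal H_k\to\mathcal H_{a+j}\otimes H\otimes\mathcal H_{j+b}$ and take coordinate $i$ in the middle.
2. Apply $\Delta_{a,j}\otimes\Delta_{j,b}$.
3. Contract the two copies of $\mathcal H_j$ by the bilinear form that equals the $q$-inner product on words. This is the right form because nestings in $\pi_0$ are inversions of the matching permutation.

The first two steps are bounded by Lemma 8 and (F1). The third has norm $n^{j/2}$. Finally, $|q|^{j(j+1)/2}n^{j/2}\le\lambda^j$. ∎

### 7.2 The vector field

Define linear functionals on polynomials by
$$\psi_i(X_w)=\frac14\sum_\pi s(\pi)\,q^{\operatorname{cr}(\pi)-1}.$$
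The sum is over pairings of equal letters in the word $iw$, and $s(\pi)$ counts the pairs that cross the pair containing the first letter. Terms with $s(\pi)=0$ are omitted.

By (F4), the pairings of $w'w''$ with exactly $s$ pairs joining $w'$ to $w''$ have total weight $\tau((X_{w'})_s(X_{w''})_s)$. Hence
$$\psi_i(f)=\frac14\sum_{s\ge1}s\,q^{s-1}\,\tau\big((\partial_if)_{s,s}\#1\big).$$
The functional $\zeta\mapsto\tau(\zeta\#1)$ on $\mathcal H_s\otimes\mathcal H_s$ has norm $n^{s/2}$. By Lemma 9, $\psi_i$ has norm at most $Ck^2\lambda^{k/2}$ on $\mathcal H_k$. Therefore $\psi_i(f)=\tau(V_if)$ for an element $V_i$ with
$$\|(V_i)_k\|_2\le Ck^2\lambda^{k/2}.\tag{6}$$
By (F3), $V_i\in A_q(n)$. Reflection of pairings shows that $V_i=V_i^*$. Each component of $V_i$ depends continuously on $q$.

By a *path* we mean a $C^1$ family $(f_q)_{q\in I}$ of noncommutative polynomials of bounded degree. A dot denotes differentiation of the coefficients in $q$. Put
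$$\nabla f=\dot f_q(X)+\sum_i\partial_if_q\#V_i\ \in A_q(n).$$
This operation satisfies the Leibniz rule and commutes with adjoints. Moreover,
$$\frac d{dq}\tau(f_q)=\tau(\nabla f).\tag{7}$$
It suffices to check (7) on a fixed monomial. By cyclic invariance, the right side then counts each crossing of each pairing once for each of its four endpoints, with weight $\frac14q^{\operatorname{cr}(\pi)-1}$. This is the derivative of the moment formula.

Now use Wick coordinates, writing $W_q$ for $W$. For a path $f_q=W_q(\xi_q)$ we have
$$\nabla\xi=\dot\xi+T\xi,\qquad T\xi:=\dot W_q(\xi)+\sum_i\partial_iW_q(\xi)\#V_i.$$
By (7) and the Leibniz rule, the $q$-dependent inner product satisfies
$$\frac d{dq}\langle\xi,\eta\rangle=\langle\nabla\xi,\eta\rangle+\langle\xi,\nabla\eta\rangle.\tag{8}$$

**Lemma 10.** *Fix $\rho\in(\sqrt\lambda,1)$. The blocks $T_{lk}:\mathcal H_k\to\mathcal H_l$ are continuous in $q$, and*
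$$\|T_{lk}\|\le C\,(1+\min(k,l))\,\rho^{|k-l|}.$$

*Proof.* Each block involves only finitely many components of the $V_i$, which gives continuity. Applying (8) to constant tensors of different degrees gives $T_{lk}=-T_{kl}^*$ for $k\ne l$. So we may assume $l\ge k$. Then $\dot W_q(\xi)$ does not contribute, since it has degree less than $k$.

Let $\zeta\in\mathcal H_a\otimes\mathcal H_b$ with $a+b<l$. A term of $\zeta\#(V_i)_d$ of degree $l$ must have $d\ge l-a-b$ and $d-x-y\ge1$. Hence the factor $|q|^{z(d-x-y)}n^{z/2}$ in (2) is at most $1$. For each $d$ there are at most $(d+1)^2$ such terms. By (6),
$$\|(\zeta\#V_i)_l\|_2\le C\rho^{\,l-a-b}\|\zeta\|_2.$$
Apply this to the components in Lemma 9. For each $j$ there are at most $k$ choices of $(a,b)$, and $l-a-b\ge l-k$. Summing over $i$, $j$ and $(a,b)$ proves the bound. ∎

### 7.3 Integration

Call a family $x_q\in A_q(n)$, $q\in I$, *parallel* if there is a sequence of paths $f^h$ with
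$$\sup_q\|f_q^h(X)-x_q\|\to0,\qquad\sup_q\|\nabla f^h\|_2\to0.$$
By the Leibniz rule, parallel families form a unital \*-algebra. By (7), $\tau(x_q)$ is independent of $q$. Hence so is
$$\|x_q\|=\lim_{j\to\infty}\tau\big((x_q^*x_q)^j\big)^{1/2j}.$$

It remains to show that, at each $q_*\in I$, every polynomial is the value of a parallel family. Then $x_0\mapsto x_q$ is a well-defined isometric, trace-preserving \*-isomorphism between dense subalgebras of $A_0(n)$ and $A_q(n)$. It extends to the C\*-algebras and to the von Neumann algebras.

Let $\Pi_h$ be the projection onto degrees at most $h$. For large $h$, solve the finite-dimensional linear equation
$$\dot\xi^h=-\Pi_hT\xi^h$$
on $I$, in the range of $\Pi_h$, with the given polynomial as its value at $q_*$.

Put $\Lambda=(1+N)^3$. By Lemma 10, the blocks of $[T,\Lambda]\Lambda^{-1}$ and of $(1+N)T\Lambda^{-1}$ are bounded by $C(1+|k-l|)^3\rho^{|k-l|}$. By the Schur test, both operators are uniformly bounded. From (8) and $\Pi_h\Lambda\xi^h=\Lambda\xi^h$ we get
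$$\Big|\frac d{dq}\|\Lambda\xi^h\|_2^2\Big|=2\big|\operatorname{Re}\langle[T,\Lambda]\xi^h,\Lambda\xi^h\rangle\big|\le C\|\Lambda\xi^h\|_2^2.$$
Gronwall's inequality bounds $\|\Lambda\xi^h\|_2$ uniformly in $h$ and $q$. Consequently
$$\|\nabla\xi^h\|_2=\|(1-\Pi_h)T\xi^h\|_2=O(1/h).$$

Apply (8) to the differences $\xi^h-\xi^{h'}$, which vanish at $q_*$. It shows that $(\xi^h)$ is Cauchy in $L^2$, uniformly in $q$. By (F3) and Hölder's inequality, every finite tensor $\zeta$ satisfies
$$\|W(\zeta)\|\le C\|(1+N)^2\zeta\|_2\le C\|\zeta\|_2^{1/3}\|\Lambda\zeta\|_2^{2/3}.$$
So $(\xi^h)$ is also Cauchy in operator norm, uniformly in $q$. Its limit is a parallel family with the prescribed value at $q_*$. This proves Theorem B. ∎
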